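# Just-Renormalizable Tensor Field Theories beyond Perturbation Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Just-renormalizable quartic tensor field theories are nonlocal quantum field theories that are known to be asymptotically free in perturbation theory. We construct them as probability measures, at small renormalized coupling, in every rank $d\ge4$. This includes the $T^4_5$ model. Only the mass, wave function and coupling are renormalized. The continuum limit is non-Gaussian, its exact running coupling decays logarithmically, and its moments are asymptotic to the renormalized perturbation series.

## 1. Introduction

Matrix models sum over discretized surfaces [1], and tensor models were designed to do the same in higher dimensions. They became analytically tractable with Gurau's large $N$ expansion [2], in which the melonic graphs dominate. By adding a Laplacian to the action, Ben Geloun and Rivasseau obtained the first renormalizable tensor field theory (TFT) [3]. Asymptotic freedom was found soon afterwards [4]. Ben Geloun then classified the renormalizable TFTs [5], and his review [6] lists four just-renormalizable, asymptotically free quartic models.

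Those results concern formal power series. They do not produce an interacting measure, as the triviality of $\phi^4_4$ illustrates [7]. Constructions exist for super-renormalizable TFTs. Delepouve and Rivasseau treated $T^4_3$ [8], Rivasseau and Vignes-Tourneret treated $T^4_4$ [9], and Chandra and Ferdinand treated both by stochastic analysis [10]. Here $T^4_d$ is the quartic melonic model with Laplacian on $U(1)^d$.

The just-renormalizable model $T^4_5$ is left open in [9, 10]. The closest work is that of Rivasseau and Vignes-Tourneret [11], who establish its power counting and control a modified renormalization group flow. Closed equations for its melonic sector appear in [12, 13], and the melonic sectors of related models are solved in [14, 15]. To our knowledge, no just-renormalizable TFT has been constructed beyond that sector.

We give such a construction for all ranks $d\ge4$. We borrow the melonic equations and normalization conditions from [12, 13], and the intermediate field representation with its resolvent bound from the loop vertex expansion [16]. We do not use a forest expansion. Once the melonic graphs are resummed, the phase of the intermediate field determinant has small variance, uniformly in the cutoff. Its modulus is monotone under an infrared regulator, and this controls the large fields.

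Section 2 states and proves the theorem. Section 3 describes what remains open.

## 2. Tensor field theories without cutoff

**TFT models.** Fix integers $D\ge1$ and $d\ge4$, and put
$$a=\frac{D(d-1)}4,\qquad \nu=\frac D{2a}=\frac2{d-1}\le\frac23 .$$
This value of $a$ makes the quartic model on $(U(1)^D)^{\times d}$ just-renormalizable. For $n\in\mathbb Z^D$ let $\varepsilon_n=|n|^{2a}$. For a tuple $q$ of such momenta let $\varepsilon_q=\sum_i\varepsilon_{q_i}$.

The cutoff $\Lambda\ge1$ restricts each index of the complex tensor $\phi_P$, $P=(p_1,\dots,p_d)$, to $I_\Lambda=\{n:\varepsilon_n\le\Lambda\}$. All other modes are set to zero. When a color $c$ is singled out, we write $P=(n,q)$ with $n=p_c$ and $q\in I_\Lambda^{d-1}$. The action is
$$S_\Lambda=\sum_P(Z\varepsilon_P+\mu)|\phi_P|^2+\frac\lambda2\sum_{c=1}^d\operatorname{Tr}M_c^2,\qquad M_c(n,n')=\sum_q\phi_{(n,q)}\bar\phi_{(n',q)} .\tag{1}$$
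For $\lambda>0$ it defines a probability measure $\mathbb P_\Lambda\propto e^{-S_\Lambda}d\phi\,d\bar\phi$, with expectation $\langle\cdot\rangle_\Lambda$. The flow is governed by the constant
$$\beta=\Big(\int_{\mathbb R^D}e^{-|x|^{2a}}dx\Big)^{d-1}.\tag{2}$$

Fix a renormalized mass parameter $m>0$. For $n\ne0$ set $P_1=(n,n,\dots,n)$, $P_1'=(-n,n,\dots,n)$, $P_2=-P_1$ and $P_2'=-P_1'$. The running coupling of a measure is
$$g_{\rm eff}(n)=-(m+d\varepsilon_n)^2\,\frac{\langle\phi_{P_1}\bar\phi_{P_1'}\phi_{P_2}\bar\phi_{P_2'}\rangle}{\langle|\phi_{P_1}|^2\rangle^2}.\tag{3}$$
This is the amputated four-point function divided by the squared wave function factor.

**Theorem.** *There is $g_0=g_0(D,d,m)>0$ such that for $0<g<g_0$ one can choose $Z_\Lambda>0$, $\mu_\Lambda\in\mathbb R$ and $\lambda_\Lambda=gZ_\Lambda$ with the following properties.*

*(i) As $\Lambda\to\infty$, $\mathbb P_\Lambda$ converges weakly to a probability measure $\mathbb P$ on the Sobolev space $H^{-\alpha}$, for every $\alpha>Dd/2-a$. All moments of the Fourier modes converge.*

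*(ii) $\mathbb P$ is not Gaussian. Its running coupling lies between two positive constant multiples of $g/(1+g\log(1+\varepsilon_n))$.*

*(iii) The theory is asymptotically free. As $\Lambda$, $n$ and $P$ tend to infinity,*
$$\frac{\lambda_\Lambda}{Z_\Lambda^2}\sim\frac1{\beta\log\Lambda},\qquad g_{\rm eff}(n)\sim\frac1{\beta\log\varepsilon_n},\qquad \langle|\phi_P|^2\rangle\sim\frac1{\beta g\,\varepsilon_P\log\varepsilon_P},$$
*where the last two statements refer to $\mathbb P$.*

*(iv) Every moment has an asymptotic expansion in $g$ to all orders, uniformly in $\Lambda$. Its coefficients, which are those of renormalized perturbation theory, converge as $\Lambda\to\infty$. Their limits give the asymptotic expansion of the moment of $\mathbb P$.*

Throughout, $g$ is small. Constants $C,c>0$, including those in $O(\cdot)$ and in two-sided bounds $\asymp$, never depend on $\Lambda$ or $g$. We write $\|\cdot\|_p$ for Schatten norms and put $\ell(s)=1+g\log(1+s)$.

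The number of $q\in(\mathbb Z^D)^k$ with $\varepsilon_q\le r$ is $\asymp(1+r)^{k\nu}$. For $k=d-1$ it is $\sim\beta r^2/2$. Summing over dyadic shells gives
$$\sum_{q\in(\mathbb Z^D)^k}(\rho+\varepsilon_q)^{-b}\le C\rho^{k\nu-b}\qquad(\rho\ge1,\ b>k\nu),\tag{4}$$
$$\sum_{q\in(\mathbb Z^D)^k}\frac{g^2}{(1+\varepsilon_q)^{k\nu}\,\ell(\varepsilon_q)^2}\le C\sum_{j\ge0}\frac{g^2}{(1+gj)^2}\le Cg .\tag{5}$$

We use four dimension-independent facts about centered Gaussian measures [17]. Gradients and Lipschitz constants refer to the quadratic form defining the measure.

- (G1) $\operatorname{Var}f\le\mathbb E|\nabla f|^2$.
- (G2) If $f$ is $L$-Lipschitz and $x>0$, the event $f\ge\mathbb Ef+x$ has probability at most $e^{-x^2/2L^2}$.
- (G3) If two covariances satisfy $\mathrm{Cov}'\le\kappa\,\mathrm{Cov}$, then $\mathbb E'f^p\le\kappa^{p/2}\mathbb Ef^p$ for every seminorm $f$ and $p\ge1$.
- (G4) The $L^p$ norms, $1\le p<\infty$, are equivalent on seminorms and on polynomials of bounded degree.

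**The melonic equation.** In this paragraph $\Lambda=\infty$ is allowed. For a continuous function $u$ of $s\in[0,\Lambda]$ with $0\le gu\le\frac12$, define
$$z(s)=1+g\int_0^{\min(s,\Lambda)}\frac{u(r)\,dr}{1+r},\qquad K(s)=s\,z(s),\qquad y_q=m+\sum_iK(\varepsilon_{q_i}).$$
Then $z\le K'\le2z$. For $r\le s$,
$$0\le z(s)-z(r)\le\frac12\log\frac{1+s}{1+r},\qquad \frac{z(s)}{z(r)}\le\Big(\frac{1+s}{1+r}\Big)^{1/2}.\tag{6}$$
Consequently, for at most $d+1$ numbers $r_i\ge0$ with sum $r$,
$$m+\sum_iK(r_i)\asymp(1+r)\,z(r).\tag{7}$$
We solve the melonic equation in the differentiated form
$$u(s)=\sum_{q\in I_\Lambda^{d-1}}b_q(s),\qquad b_q(s)=\frac{(1+s)\,z(s)^2K'(s)}{y_q\,(y_q+K(s))^2}.\tag{8}$$

**Lemma 1.** *There are constants $0<u_-<u_+$ such that (8) has exactly one continuous solution $u_\Lambda$ with values in $[u_-,u_+]$. At fixed $g$, $u_\Lambda\to u_\infty$ locally uniformly. Moreover $u_\Lambda(s)\to\beta$ when $s\to\infty$ and $\Lambda/s\to\infty$.*

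*Proof.* For $j\in\mathbb Z$, let $\mathcal S_j$ be the set of $q$ with $2^j\le(1+\varepsilon_q)/(1+s)<2^{j+1}$. It has at most $C4^j(1+s)^2$ elements. By (7),
$$b_q(s)\asymp\frac{(1+s)\,z(s)^3}{(1+\varepsilon_q)\,z(\varepsilon_q)\,(1+s+\varepsilon_q)^2\,z(s+\varepsilon_q)^2},$$
so (6) gives
$$\sum_{q\in\mathcal S_j}b_q(s)\le C2^{-|j|/2}.\tag{9}$$
There are at least $c(1+s)^2$ tuples with $\varepsilon_q\le s$, and each has $b_q(s)\ge c(1+s)^{-2}$. Thus $u_-\le\sum_qb_q\le u_+$ with constants independent of $u$. If $gu_+\le\frac12$, the right side of (8) maps the continuous functions with values in $[u_-,u_+]$ to themselves.

To see that this map is a contraction, vary $u$ within this convex set in a direction $\delta u$. Let $\eta=\sup|\delta u|$ and $\psi=\delta\log z$. The lower bound on $u$ gives $|\psi|\le\eta/u_-$, and hence
$$|\psi'(s)|=\frac{g\,|\delta u-u\psi|}{(1+s)\,z}\le\frac{Cg\eta}{1+s}.$$
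Now $b_q$ depends on $u$ only through two ratios:
$$b_q=(1+s)\,\frac{K'}{z}\,\Big(\frac{y_q}{z}\Big)^{-1}\Big(\frac{y_q}{z}+s\Big)^{-2},\qquad z=z(s).$$
For the first, $K'/z\ge1$ and $\delta(K'/z)=s\psi'=O(g\eta)$. For the second,
$$\delta\log\frac{y_q}{z(s)}=\psi(\varepsilon_q)-\psi(s)+\frac{m[\psi(0)-\psi(\varepsilon_q)]+\sum_iK(\varepsilon_{q_i})[\psi(\varepsilon_{q_i})-\psi(\varepsilon_q)]}{y_q}.$$
The fraction is $O(g\eta)$, by (7) and the inequality $(1+r)\log\frac{1+\varepsilon_q}{1+r}\le1+\varepsilon_q$. Therefore $|\delta b_q|\le Cg\eta(1+|j|)\,b_q$ on $\mathcal S_j$. By (9), the map has Lipschitz constant $Cg<1$ in the supremum norm.

The functions $z_\Lambda$ are uniformly Lipschitz, so every sequence $\Lambda\to\infty$ has a subsequence along which they converge locally uniformly. The same then holds for $\Sigma(s)=\sum_qy_q^{-1}(y_q+K(s))^{-2}$, whose terms are bounded by $(m+\varepsilon_q)^{-3}$. Equation (8) can be written
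$$u=\frac{(1+s)\,z^3\,\Sigma}{1-g\,s\,z^2\,\Sigma},$$
with denominator at least $\frac12$. So $u_\Lambda$ converges along the subsequence to a solution for $\Lambda=\infty$. By uniqueness, the limit is $u_\infty$.

Finally, fix a large $L$ and let $s,\Lambda/s\to\infty$. By (9), the tuples with $\varepsilon_q/s\notin[1/L,L]$ contribute $O(L^{-1/2})$. For $r\le Ls$, (6) gives $|K(r)-r\,z(s)|\le C_Ls$, while $z(s)\to\infty$. The remaining tuples therefore satisfy $b_q(s)\sim s/(\varepsilon_q(\varepsilon_q+s)^2)$ uniformly. Their sum tends to $\int_{1/L}^L\beta(1+x)^{-2}dx$. Let $L\to\infty$. ∎

From now on $u=u_\Lambda$, so that $z\asymp\ell$ on $[0,d\Lambda]$.

**Bare parameters.** Let $\Lambda<\infty$. Equation (8) says that the quantity
$$\frac1Z:=\frac1{z(s)}-g\sum_q\frac1{y_q\,(y_q+K(s))}\tag{10}$$
does not depend on $s\in[0,\Lambda]$. At $s=\Lambda$ we have $y_q+K(\Lambda)\le C(1+\Lambda)z(\Lambda)$, so the sum is at most $Cu(\Lambda)/z(\Lambda)^2$. Hence $Z>0$ and
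$$z(\Lambda)\le Z\le z(\Lambda)+Cg\le2z(\Lambda).\tag{11}$$
Define
$$G(P)=\frac1{m+\sum_cK(\varepsilon_{p_c})},\qquad T(n)=\sum_qG(n,q),\qquad\lambda=gZ,\qquad\mu=m-d\lambda T(0).$$
Multiplying (10) by $ZK(s)$ gives
$$Zs=K(s)+\lambda\sum_q\Big(\frac1{y_q}-\frac1{y_q+K(s)}\Big).\tag{12}$$
It follows that $G(P)^{-1}=Z\varepsilon_P+\mu+\lambda\sum_cT(p_c)$, which is the closed equation of [12, 13]. Regarding $T$ as a diagonal matrix, we can rewrite the action exactly as
$$S_\Lambda=\sum_PG(P)^{-1}|\phi_P|^2+\frac\lambda2\sum_c\operatorname{Tr}(M_c-T)^2+\text{const}.\tag{13}$$

Define the resummed vertex $\Delta$ by
$$\Delta(n,n')^{-1}=\lambda^{-1}+\sum_qG(n,q)\,G(n',q).$$
Taking divided differences in (12) yields
$$\Delta(n,n')=g\,\frac{K(\varepsilon_n)-K(\varepsilon_{n'})}{\varepsilon_n-\varepsilon_{n'}},\qquad 0\le\frac{\Delta(n,n')}g-z\big(\max(\varepsilon_n,\varepsilon_{n'})\big)\le gu_+ .\tag{14}$$
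The quotient means $K'$ when $\varepsilon_n=\varepsilon_{n'}$. The identity is a form of the melonic Ward identity [12, 18]. In particular $G(0)^{-1}=m$, $K'(0)=1$ and $\Delta(0,0)=g$. These are the melonic BPHZ conditions of [13].

**Intermediate fields.** Introduce Hermitian matrices $\sigma_1,\dots,\sigma_d$ indexed by $I_\Lambda$, with $\sigma_c$ acting on the index of color $c$. Put
$$X_c=G^{1/2}\sigma_cG^{1/2},\qquad X=\sum_cX_c,\qquad R=(1+iX)^{-1}.$$
Since $X$ is Hermitian, $\|R\|\le1$. In (13), write each factor $e^{-\frac\lambda2\operatorname{Tr}(M_c-T)^2}$ as a Gaussian average of $e^{-i\operatorname{Tr}\sigma_c(M_c-T)}$. Integrating over $\phi$ leaves the weight
$$\exp\Big(-\frac1{2\lambda}\sum_c\operatorname{Tr}\sigma_c^2+i\operatorname{Tr}X\Big)\det(1+iX)^{-1}.\tag{15}$$
The quadratic part of its logarithm is $-Q/2$, where
$$Q=\frac1\lambda\sum_c\operatorname{Tr}\sigma_c^2+\operatorname{Tr}X^2=\sum_{c,n,n'}\frac{|\sigma_c(n,n')|^2}{\Delta(n,n')}+Y,\qquad Y=\sum_{c\ne c'}\operatorname{Tr}X_cX_{c'} .$$

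Let $\mathbb E$ denote the Gaussian expectation with weight $e^{-(Q-Y)/2}$. We realize all cutoffs on one probability space by writing $\sigma_c(n,n')=\Delta(n,n')^{1/2}h_c(n,n')$. Here the $h_c$ are independent infinite GUE arrays with $\mathbb E|h_c(n,n')|^2=1$, and $X$ is extended by zero outside the cutoff. Relative to $\mathbb E$, the weight (15) is proportional to
$$W=e^U,\qquad U=-\tfrac12Y+A+i\Theta,$$
$$A=\tfrac12\operatorname{Tr}\big[X^2-\log(1+X^2)\big],\qquad\Theta=\operatorname{Tr}\big[X-\arctan X\big].$$
Note that $0\le A\le\frac14\|X\|_4^4$. Wick's theorem for $\phi$ gives
$$\Big\langle\prod_{j=1}^k\phi_{P_j}\bar\phi_{P_j'}\Big\rangle_\Lambda=\frac{\mathbb E[W\Phi]}{\mathbb E[W]},\qquad\Phi=\sum_{\pi\in\mathfrak S_k}\prod_j\big(G^{1/2}RG^{1/2}\big)_{P_jP'_{\pi(j)}},\tag{16}$$
for arbitrary momenta $P_j,P_j'$. Moments with unequal numbers of $\phi$ and $\bar\phi$ vanish.

We also need an infrared regulator $t\ge0$. Set
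$$G_t=\min\big(G,\ (m+K(t))^{-1}\big),$$
and define $X_t,\Delta_t,Q_t,Y_t$ by replacing $G$ with $G_t$, keeping $\sigma$ and $\lambda$ fixed. For $t=0$ nothing changes.

**Lemma 2.** *Uniformly in $t\ge0$,*
$$\Delta_t(n,n')\le2g\,z\big(t+\max(\varepsilon_n,\varepsilon_{n'})\big),\tag{17}$$
$$v_t(n,n';q):=\Delta_t(n,n')\,G_t(n,q)\,G_t(n',q)\le\frac{Cg}{(1+t+\varepsilon_n+\varepsilon_q)(1+t+\varepsilon_{n'}+\varepsilon_q)\,\ell(\varepsilon_q)}.\tag{18}$$
*In the variables $\sigma_c(n,n)/\Delta_t(n,n)^{1/2}$, the quadratic form $Y_t$ has zero diagonal and Hilbert–Schmidt norm $O(\sqrt g)$. In particular $Q_t\ge\frac12\sum|\sigma_c(n,n')|^2/\Delta_t(n,n')$.*

*Proof.* Let $s=t+\max(\varepsilon_n,\varepsilon_{n'})$. Since $z$ is nondecreasing, $K$ is superadditive. Hence $G_t(n,q)$ and $G_t(n',q)$ are both at least $(y_q+K(s))^{-1}$. If $s\le\Lambda$, the derivative of (12) gives $\Delta_t\le gK'(s)$. If $s>\Lambda$, use $\Delta_t\le\lambda$ and (11). This proves (17).

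By (7),
$$G_t(P)^{-1}\asymp(1+t+\varepsilon_P)\,z(t+\varepsilon_P).\tag{19}$$
In $v_t$, the propagator with the larger momentum absorbs the factor $z$ from (17). This proves (18).

Only diagonal entries of the $\sigma_c$ enter $Y_t$. For $c\ne c'$ its normalized kernel is
$$\Delta_t(n,n)^{1/2}\Delta_t(n',n')^{1/2}\sum_{r\in I_\Lambda^{d-2}}G_t(n,n',r)^2\le\frac{Cg}{(1+\varepsilon_n+\varepsilon_{n'})^{\nu}\,\ell(\varepsilon_n+\varepsilon_{n'})}.\tag{20}$$
Here we used (17), (19), (4) and $(d-2)\nu-2=-\nu$. Now apply (5) with $k=2$. ∎

**Gaussian estimates.** The next lemma shows that the exponent $U$ is small and has a limit.

**Lemma 3.** *We have*
$$\mathbb E\|X\|_4^4+\mathbb EY^2+\mathbb E\Theta^2+\mathbb E(\operatorname{Tr}X^3)^2\le Cg,\qquad\mathbb E\,e^{2|Y|}\le C .$$
*As $\Lambda\to\infty$, both $W$ and $X$ converge in probability, the latter in the norm $\|\cdot\|_4$.*

*Proof.* The bounds on $Y$ follow by diagonalizing the traceless form of Lemma 2. By Lemma 1 and (14), $G$ and $\Delta$ converge pointwise. The bound (20) does not depend on $\Lambda$, so the kernel of $Y$ converges in Hilbert–Schmidt norm. Thus $Y$ converges in $L^2$.

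The operator $X_c$ is block diagonal in $q$, with blocks $v_0(n,n';q)^{1/2}h_c(n,n')$. If $X^w$ has blocks $w(n,n';q)\,h_c(n,n')$, with $w$ real and symmetric, the three Wick pairings give
$$\mathbb E\|X^w\|_4^4\le3\sum_{q,n}\Big(\sum_{n'}w(n,n';q)^2\Big)^2.\tag{21}$$
Let $e_P$ be the basis vector with label $P=(n,q)$. By (18) and (4),
$$\mathbb E\|X_ce_P\|^2=\sum_{n'}v_0(n,n';q)\le\frac{Cg\,(1+\varepsilon_q)^{\nu-1}}{(1+\varepsilon_P)\,\ell(\varepsilon_q)}.\tag{22}$$
Squaring and summing over $n$ and $q$, we obtain
$$\mathbb E\|X_c\|_4^4\le C\sum_q\frac{g^2(1+\varepsilon_q)^{3\nu-4}}{\ell(\varepsilon_q)^2}\le Cg.\tag{23}$$
The last step uses (5) and $3\nu-4\le-2$, which is the condition $d\ge4$.

Apply (21) to the difference of two cutoffs and use dominated convergence with the bound (18). This gives $\mathbb E\|X_\Lambda-X_{\Lambda'}\|_4^4\to0$. Hölder's inequality for traces gives
$$|A(X)-A(X')|\le\|X-X'\|_4\,(\|X\|_4+\|X'\|_4)^3,$$
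so $A$ converges in probability.

It remains to treat the phase. The definition of $\Delta$ implies $\|X_c\|_2\le\|h_c\|_2$. Hence the linear map $\mathcal A_\Lambda:h\mapsto X$ between Hilbert–Schmidt spaces has norm at most $\sqrt d$. The function $\Theta$ is odd in $h$, and
$$\nabla_h\Theta=\mathcal A_\Lambda^*\,\chi(X),\qquad\chi(x)=\frac{x^2}{1+x^2}.$$
By (G1), $\mathbb E\Theta^2\le d\,\mathbb E\|X\|_4^4$. The same argument bounds $\operatorname{Tr}X^3$.

The resolvent identity gives $\|\chi(X)-\chi(X')\|_2\le\|X^2-X'^2\|_2$. So $\chi(X_\Lambda)$ converges in mean square in Hilbert–Schmidt norm. The maps $\mathcal A_\Lambda^*$ are uniformly bounded and converge on matrices with finitely many nonzero entries, so they converge strongly. Therefore $\nabla_h\Theta_\Lambda$ converges in $L^2$. Applying (G1) to $\Theta_\Lambda-\Theta_{\Lambda'}$ shows that $\Theta_\Lambda$ converges in $L^2$. ∎

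**Large fields.** Convergence in probability is not enough to pass to the limit in (16). Since $\lambda_\Lambda\to\infty$, the Gaussian factor in (15) disappears, and integrability must come from the determinant.

Let $t_k=2^k-1$. Let $\Omega_k$ be the event that $k$ is the least nonnegative integer with
$$\|X_{t_k}\|_4^4\le2^{5k/3}.$$
These events partition the probability space, because $\|X_t\|_4\le\|X\|_4$.

**Lemma 4.** *Let $f$ be a seminorm in $\sigma$ with $\mathbb Ef^2\le1$, and let $p\ge1$. Then*
$$\mathbb E\big[|W|(1+f)^p;\,\Omega_k\big]\le C_p\,e^{-c2^k/g}\qquad(k\ge1),\tag{24}$$
$$\mathbb E\big[|W-1|(1+f)^p\big]\le C_p\sqrt g .\tag{25}$$
*The family $(W_\Lambda)$ is uniformly integrable.*

*Proof.* Fix $k\ge1$ and put $t=t_k$. Let $\gamma_t$ be the Gaussian probability measure $\mathcal Z_t^{-1}e^{-Q_t/2}d\sigma$. By Lemma 2, (6) and (14), its covariance is at most $Ck$ times that of $\mathbb E$.

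*Step 1: change of Gaussian.* We have $X_t=BXB$ with $B=(G_t/G)^{1/2}\le1$. Each singular value of $X_t$ is therefore at most the corresponding singular value of $X$. Thus
$$|\det(1+iX)|^{-1}\le\det(1+X_t^2)^{-1/2}\le\exp\big(-\tfrac12\operatorname{Tr}X_t^2+\tfrac14\operatorname{Tr}X_t^4\big).$$
Insert this in (15), and use $\mathbb Ee^{-Y/2}\le C$, the Cauchy–Schwarz inequality, (G3) and (G4). The result is
$$\mathbb E\big[|W|(1+f)^p;\,\Omega_k\big]\le C_p\,k^{p/2}\,e^{2^{5k/3}}\,\frac{\mathcal Z_t}{\mathcal Z_0}\,\gamma_t(\Omega_k)^{1/2}.\tag{26}$$

*Step 2: the normalizations.* Jensen's inequality gives
$$\log\frac{\mathcal Z_t}{\mathcal Z_0}\le\frac12\int(Q_0-Q_t)\,d\gamma_t .$$
Since $B(P)=1$ when $\varepsilon_P>dt$, we have $Q_0-Q_t\le2\sum_{\varepsilon_P\le dt}\|Xe_P\|^2$. By (G3), (22) and (4),
$$\log\frac{\mathcal Z_t}{\mathcal Z_0}\le Ckg\sum_{\varepsilon_q\le dt}(1+\varepsilon_q)^{2\nu-2}\le Ckg\,2^{4k/3}.$$

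*Step 3: the probability of $\Omega_k$.* On $\Omega_k$ the defining inequality fails at $k-1$. By (19), $G_{t_{k-1}}\le CG_t$, so $\|X_t\|_4\ge c2^{5k/12}$ on $\Omega_k$. By (G3) and Lemma 3, the mean of $\|X_t\|_4$ under $\gamma_t$ is at most $Ck^{1/2}g^{1/4}$. For small $g$ this is less than half the lower bound, for every $k$.

To estimate the Lipschitz constant, bound the Schatten 4-norm of each block by its Hilbert–Schmidt norm. Lemma 2 and (4) give
$$\|X_t\|_4^4\le C\,Q_t^2\sum_q\sup_{n,n'}v_t(n,n';q)^2\le Cg^2(1+t)^{-2}Q_t^2 .$$
The seminorm $\|X_t\|_4$ thus has squared Lipschitz constant at most $Cg2^{-k}$. By (G2),
$$\gamma_t(\Omega_k)\le\exp\big(-c\,2^{11k/6}/g\big).$$
Since $11/6>5/3>4/3$, this factor dominates the others in (26). This proves (24).

*Step 4: consequences.* On $\Omega_0$ we have $A\le\frac14$, so $|W-1|\le|U|\,e^{1/4+|Y|/2}$. Lemma 3 gives $\mathbb E[|U|^2;\Omega_0]\le Cg$, and shows that $\Omega_0^c$ has probability at most $Cg$. Hölder's inequality and (24) now give (25).

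On $\Omega_0\cup\dots\cup\Omega_k$ we have $\|X\|_4\le C_k$, since $G/G_{t_j}\le1+K(t_k)/m$ for $j\le k$. On this set $|W|\le C_ke^{|Y|/2}$, which is bounded in $L^2$. By (24), the integral of $|W|$ over the complement tends to zero as $k\to\infty$, uniformly in $\Lambda$. This proves uniform integrability. ∎

**The continuum limit.** We can now prove the first three parts of the theorem.

*Proof of (i).* By Lemmas 3 and 4, $W_\Lambda$ converges in $L^1$ to some $W_\infty$. By (25), $|\mathbb EW_\Lambda|\ge\frac12$. The function $\Phi$ in (16) is uniformly bounded and converges in probability. Hence all moments converge.

Moreover $\langle|\phi_P|^{2k}\rangle_\Lambda\le C\,k!\,(m+\varepsilon_P)^{-k}$. This bound ensures that the limiting moments determine the finite-dimensional laws. For $k=1$ it bounds the second moment of the $H^{-\alpha}$ norm, for every $\alpha>Dd/2-a$. Compactness of the Sobolev embeddings then gives tightness, and (i) follows.

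*Proof of (ii) and (iii).* Since $|R_{PP}-1|\le\|Xe_P\|$, the bounds (22) and (25) give
$$\langle|\phi_P|^2\rangle=G(P)\Big(1+O\big(\sqrt{g/(1+\varepsilon_P)}\,\big)\Big),\tag{27}$$
for finite $\Lambda$ and hence in the limit.

Now take the four momenta in (3). They share the same value $G_*$ of $G$. Write $s=\varepsilon_n$, $\Delta_*=\Delta(n,-n)$ and $h_*=h_1(n,-n)$. Then
$$X_{P_1P_1'}=\overline{X_{P_2P_2'}}=G_*\Delta_*^{1/2}h_*,\qquad X_{P_1P_2'}=X_{P_2P_1'}=0 .$$
Let $\xi$ be the sum of the four norms $\|Xe_P\|$, divided by $(gG_*)^{1/2}$. By (22), $\mathbb E\xi^2\le C$. We have $R=1-iX-XRX$ and $|(XRX)_{PP'}|\le\|Xe_P\|\,\|Xe_{P'}\|$. Therefore
$$\Phi=G_*^4\Big(-\Delta_*|h_*|^2+O\big(g\Delta_*^{1/2}|h_*|\,\xi^2+g^2\xi^4\big)\Big).$$
Using (25) and $\Delta_*\ge gz(s)$, we find
$$-\frac{\langle\phi_{P_1}\bar\phi_{P_1'}\phi_{P_2}\bar\phi_{P_2'}\rangle}{G_*^4\Delta_*}=1+\frac{\mathbb E[W(|h_*|^2-1)]}{\mathbb EW}+O\big(\sqrt{g/z(s)}\,\big).\tag{28}$$
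The bound $\mathbb E[|W|\,|h_*|^4]\le C$ and the $L^1$ convergence of $W$ extend (28) to $\Lambda=\infty$.

The middle term of (28) is $O(\sqrt g)$, by (25) and $\mathbb E|h_*|^2=1$. For $\Lambda=\infty$ it also tends to zero as $n\to\infty$. Indeed, truncating $|h_*|^2$ at level $L$ costs $O(1/L)$, uniformly in $n$. After truncation, approximate $W_\infty$ in $L^1$ by a function of finitely many entries of $h$. That function is independent of $h_*$ for large $n$.

The ratios $\Delta_*/(gz(s))$ and $(m+ds)\,G_*\,z(s)$ are $1+O(g)$ and tend to $1$ as $s\to\infty$. Combining this with (27) and (28) gives
$$g_{\rm eff}(n)=\frac g{z_\infty(\varepsilon_n)}\,(1+r_n),\qquad|r_n|\le C\sqrt g,\qquad r_n\to0\ \text{ as }n\to\infty .\tag{29}$$
Since $z_\infty\asymp\ell$, this proves the bounds in (ii).

The measure is invariant under $\phi_P\mapsto e^{i\sum_c\theta_c(p_c)}\phi_P$ for arbitrary real functions $\theta_c$. Its only nonzero moments of order one or two are therefore the $\langle|\phi_P|^2\rangle$. A Gaussian measure with this symmetry has $g_{\rm eff}=0$. So $\mathbb P$ is not Gaussian.

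Finally, Lemma 1 and (11) give $z_\infty(s)\sim\beta g\log s$ and $Z_\Lambda\sim\beta g\log\Lambda$. By (6), $G(P)^{-1}\sim\varepsilon_P\,z_\infty(\varepsilon_P)$ for $\Lambda=\infty$. Together with $\lambda/Z^2=g/Z$, (27) and (29), this proves (iii). ∎

**Perturbation theory.** It remains to prove (iv). Constants may now depend on the order of expansion and on the external momenta.

*Step 1: expansion of the propagators.* Call a quantity depending on $g$, $\Lambda$ and some momenta *expandable to order $k$* if it equals
$$\sum_{j<k}f_j\,g^j+O(g^k\log^b\rho),\qquad f_j=O(\log^b\rho),$$
for some $b$. Here the $f_j$ do not depend on $g$, and $\rho$ is $3$ plus the sum of the variables $s,\varepsilon$ involved.

The function $u$ is bounded, hence expandable to order $0$. Suppose it is expandable to order $k$. Then $z$ and $K'$ are expandable to order $k+1$, with constant term $1$. So are $y_q/(m+\varepsilon_q)$ and $(y_q+K(s))/(m+\varepsilon_q+s)$, which are averages of values of $z$. These averages are at least $1$, so their inverses are expandable to order $k+1$ too.

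Thus $b_q$ equals its value at $u=0$ times a factor expandable to order $k+1$. The bound (9) holds at $u=0$ and allows us to sum over $q$. Hence $u$ is expandable to order $k+1$. By induction and (14), $(m+\varepsilon_P)G(P)$ and $\Delta(n,n')$ are expandable to every order.

*Step 2: reduction to finitely many graphs.* Fix $N\ge3$. Define $\Phi_N$ by replacing $R$ with $\sum_{j\le N}(-iX)^j$ in $\Phi$, and put
$$U_N=-\frac Y2+\sum_{j=3}^N\frac{\operatorname{Tr}(-iX)^j}{j}.$$
The truncation errors in $R$ and $U$ are at most $\|X\|_4^{N+1}$. By Lemma 3 and (G4), in every $L^p$ we have $\|X\|_4=O(g^{1/4})$ and $U,U_N=O(g^{1/2})$. In particular, the probability of $\Omega_0^c$ is smaller than any power of $g$. Taylor's formula for $e^U$ on $\Omega_0$, and (24) on its complement, give
$$\mathbb E[W\Phi]=\sum_{j\le N}\frac{\mathbb E[\Phi_NU_N^j]}{j!}+O(g^{N/4}).$$
The same holds with $\Phi=1$. Dividing, we find that (16) equals
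$$\sum_{j\le N}\frac1{j!}\,\mathrm{Cum}(\Phi_N,\underbrace{U_N,\dots,U_N}_{j})+O(g^{N/4}),$$
where Cum denotes the joint cumulant under $\mathbb E$.

By Wick's theorem, this is a finite sum of graphs without vacuum components. Each graph consists of open chains of lines $G$, coming from $\Phi_N$, and closed loops of lines $G$, coming from $U_N$. These are joined by colored edges $\Delta$. Every loop either has valence at least three, or has valence two with edges of different colors.

*Step 3: power counting.* Give an internal line with momentum $P$ the scale $i$ defined by $2^i\le1+\varepsilon_P<2^{i+1}$. A closed face has at most $C2^{\nu i}$ momenta, where $i$ is the lowest scale along it. As in [5, 6], the sum of $\prod_{\rm lines}(m+\varepsilon_P)^{-1}$ at fixed scales is therefore at most
$$C\prod_{i=1}^{i_{\max}}\prod_H2^{\omega(H)},\qquad\omega(H)=\nu F(H)-L(H).$$
Here $H$ runs over the connected components of the subgraph formed by the lines of scale at least $i$ and their adjacent edges. It has $L(H)\ge1$ lines and $F(H)$ closed faces.

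Suppose $H$ has $E$ edges, $V_0$ complete loops and $V_1$ open chains. An end of an edge with no adjacent line in $H$ counts as a chain. There is no vacuum component, so $V_1\ge1$. We have $L=2E-V_1$, and the number of independent cycles is $\kappa=E-V_0-V_1+1$.

Start from the isolated loops and chains, which carry $dV_0$ closed faces. The $V_0$ edges of a spanning forest rooted at the chains each remove one closed face. The $V_1-1$ edges that join its trees create none. Each remaining edge creates at most one. Hence $F\le(d-1)V_0+\kappa$, and
$$\omega(H)\le2-V_1-(2-\nu)\kappa .$$
This is at most $-\frac13$ unless $\kappa=0$ and $V_1\le2$.

In that case $H$ is a tree in which no loop is a leaf. It must be a path joining two chains through $V_0\ge1$ loops of valence two. Attach the loops successively to the first chain. The last edge differs in color from the preceding one, so it removes one more closed face. Thus $F=(d-1)V_0-1$, $L=2V_0$ and $\omega=-\nu$.

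The sum at fixed scales is therefore at most $C2^{-c\,i_{\max}}$. Both the number of scale assignments and the logarithms of Step 1 grow only polynomially in $i_{\max}$. Each graph thus has an expansion to every order, with bounds uniform in $\Lambda$.

*Step 4: passage to the limit.* Taking $N\ge4k$, we see that each moment equals $\sum_{j<k}c_{j,\Lambda}\,g^j+O(g^k)$, uniformly in $\Lambda$. At finite $\Lambda$, asymptotic expansions are unique, so the $c_{j,\Lambda}$ are the perturbative coefficients in the melonic BPHZ scheme. The moments converge for every small $g$. Induction on $j$ then gives
$$\limsup_{\Lambda,\Lambda'\to\infty}|c_{j,\Lambda}-c_{j,\Lambda'}|\le Cg$$
for every small $g$. So the coefficients converge, and the expansion passes to the limit. ∎

**Constructed TFTs.** The table compares the theorem with the just-renormalizable quartic models of [6]. In it, $\Gamma$ is Euler's function and AF means asymptotically free.

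| Group | $d$ | $a$ | Status in [6] | Present result |
|---|---|---|---|---|
| $U(1)$ | 5 | $1$ | perturbatively AF | constructed and AF, $\beta=\pi^2$ |
| $U(1)$ | 4 | $3/4$ | perturbatively AF | constructed and AF, $\beta=8\,\Gamma(5/3)^3$ |
| $U(1)^D$ | $\ge4$ | $D(d-1)/4>1$ | not considered | constructed and AF, $\beta$ given by (2) |
| $U(1)$ | 3 | $1/2$ | perturbatively AF | not covered |
| $U(1)^2$ | 3 | $1$ | perturbatively AF | not covered |

For $T^4_5$, the value $\beta=\pi^2$ agrees with the one-loop coefficient $-4\pi^2$ of [13], whose coupling is $g/2$ and whose cutoff is $\sqrt\Lambda$.

## 3. Conclusion

At small positive coupling, the just-renormalizable quartic melonic TFTs of rank $d\ge4$ exist as non-Gaussian probability measures. For these models, renormalizability and asymptotic freedom now hold for the exact correlation functions, with all non-melonic contributions included. Asymptotic freedom also plays a role in the proof, since it supplies the logarithms that make the borderline sum (5) converge.

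Three questions remain open. We have treated only real $g$, so analyticity in the coupling and Borel summability, which belong to the program of [11], are not established. In rank 3 the sum (23) diverges like a power of the cutoff, and a further resummation would be needed to control the phase. Finally, the method relies on the quartic intermediate field representation and does not determine the ultraviolet behavior of the sextic models of [6].
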